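\documentclass[11pt,letterpaper]{amsart}
\usepackage[letterpaper,margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate,parskip,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bS}{\mathbf{S}}
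\newcommand{\bV}{\mathbf{V}}
\newcommand{\bW}{\mathbf{W}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\Ws}{\mathrm{W}^*}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sa}{sa}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ran}{ran}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}

\title{The Exact Range of the Inequality $\chi \leq \chi^*$ for Conditional Free Entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inequality $\chi \leq \chi^*$ between Voiculescu's two free entropies is due to Biane-Capitaine-Guionnet, and its conditional version to Jekel-Pi. It was recently shown to be strict for certain tuples with a very large number of variables. We determine all values of the pair $(\chi,\chi^*)$ on Connes-embeddable tuples of given second moment, for every number of variables and every separable embeddable conditioning algebra. Apart from the classical case of one unconditioned variable, the inequality and the extremality of semicircular families are the only constraints. Moreover, there is an embeddable pair with $\chi^*$ arbitrarily close to its maximum that generates a strongly $1$-bounded von Neumann algebra. Hence the microstates and non-microstates free entropy dimensions also differ.
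\end{abstract}

\maketitle

\section{Introduction}

Voiculescu defined two entropies for a tuple $\bX = (X_1,\dots,X_m)$ of self-adjoint non-commutative random variables. The \emph{microstates free entropy} $\chi(\bX)$ measures the volume of the set of matrix approximations of $\bX$ \cite{VoiFE2}, and it has strong consequences for the von Neumann algebra $\Ws(\bX)$ \cite{VoiFE3,Jung07,Hayes}. The \emph{non-microstates free entropy} $\chi^*(\bX)$ is an integral of free Fisher information along the free heat flow \cite{VoiFE5}. Both have versions conditioned on a subalgebra $\cB$, written $\overline{\chi}(\bX \mid \cB)$ \cite{Shl02} and $\chi^*(\bX : \cB)$ \cite{VoiFE5}.

The unification problem \cite{VoiSurvey} asks how these quantities are related. They agree for one unconditioned variable \cite{VoiFE5} and for free Gibbs laws with suitable convex potentials \cite{Dab16,Jek20}. Biane, Capitaine, and Guionnet \cite{BCG} proved that $\chi \leq \chi^*$ always holds, and Jekel and Pi \cite[Theorem 6.4]{JP} proved
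\begin{equation} \label{eq: JP}
\overline{\chi}(\bX \mid \cB) \leq \chi^*(\bX : \cB).
\end{equation}
The failure of Connes embedding \cite{MIP} gives tuples with $\chi^* > -\infty$ and no matrix approximations at all, so the substance of the problem lies in the embeddable case. There, OpenAI \cite{OpenAI} recently found a tuple with $-\infty < \chi \leq \chi^* - 1/2$, using $2^{64}+1$ variables. Jekel \cite{Jek26} gave a variant, valid from about $5.5 \times 10^{15}$ variables on, which also separates the free and classical Fisher informations. Both examples are semicircular perturbations of embeddable tuples, which forces $\chi$ to be finite. They leave open what happens for few variables, how large the gap can be when $m$ is fixed, and whether finiteness of $\chi^*$ says anything about the size of the microstate spaces.

In this paper we answer these questions by completing \eqref{eq: JP} to an exact description of the pair of entropies. Write $c_m = \frac{m}{2} \log 2\pi e$ for the entropy of a standard free semicircular $m$-tuple. We show the following.
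\begin{itemize}
\item Let $\cB$ be separable and embeddable, and let $(m,\cB) \neq (1,\C)$. On the $m$-tuples with $\norm{\bX}_2^2 = m$ and $\Ws(\cB,\bX)$ embeddable, the pair $(\overline{\chi}(\bX \mid \cB), \chi^*(\bX:\cB))$ takes exactly the values
\[
\{(a,b) : -\infty \leq a \leq b < c_m\} \cup \{(c_m,c_m)\}.
\]
(Theorem \ref{thm: range})
\item For every $m \geq 2$ and $\epsilon > 0$, there is an embeddable $m$-tuple with $\norm{\bX}_2^2 = m$ and $\chi^*(\bX) > c_m - \epsilon$ such that $\Ws(\bX)$ has $1$-bounded entropy zero. Its free entropy dimensions are $\delta_0(\bX) = 1$ and $\delta^*(\bX) = m$. (Theorem \ref{thm: dimension})
\item Already for two variables, $\chi^*$ satisfies neither the chain rule nor the change of variables formula for linear maps. (Corollary \ref{cor: chain})
\end{itemize}

For $m = 2$ and $\cB = \C$, our extreme example is a limit of pairs consisting of a diagonal matrix $X_1$ and a Gaussian band matrix $X_2$, as in \cite{Shl96}. The variance profile is a singular Riesz product. The microstates of $X_2$ are therefore concentrated near subspaces of negligible dimension determined by $X_1$. However, each factor of the Riesz product has very small Fourier coefficients, and we show that it stays invisible to the conjugate variables until the noise is small enough to resolve the corresponding digits of $X_1$. Once visible, each factor increases our bound for the Fisher information of $X_2$ only by a constant factor. The scales are so far apart that the total cost in $\chi^*$ is small.

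Several ingredients come from earlier work. The idea of a block structure hidden by semicircular noise is from \cite{OpenAI}. So is the method of bounding Fisher information by testing a cumulant expansion against Wick polynomials, which builds on Voiculescu's higher conjugate variables (see \cite{Jek26} for its relation to Stein kernels). The fact that singular bimodules have few microstates goes back to \cite{VoiFE3}; see also \cite{HS11,Hayes,MS}. What we add is an operator-valued cumulant estimate that applies at infinitely many scales, a commutator estimate for the variable carrying the digits, and a family whose microstates entropy can be computed exactly.

The paper is organized as follows:
\begin{itemize}
\item \S \ref{sec: background} collects the facts we use about semicircular families and the two entropies.
\item \S \ref{sec: construction} constructs a family of tuples $\bX_s$, $s \in [0,1]$.
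\item \S \ref{sec: microstates} computes their conditional microstates entropy.
\item \S \ref{sec: non-microstates} shows that their non-microstates entropy is nearly maximal and continuous in $s$.
\item \S \ref{sec: main} deduces the main results.
\end{itemize}

\section{Background on operator algebras and free probability} \label{sec: background}

All von Neumann algebras carry a faithful normal tracial state $\tau$, and $E_{\cN}$ is the trace-preserving conditional expectation onto $\cN$. For tuples, $\norm{\bX}_2^2 = \sum_i \norm{X_i}_2^2$. A separable algebra is \emph{embeddable} if it embeds in a matrix ultraproduct $\mathbb{M}_{\cU} = \prod_{\cU} M_n(\C)$; it then does so for every non-principal ultrafilter $\cU$ on $\N$. The letter $\bS$ always denotes a standard free semicircular $m$-tuple that is free from the other data under discussion.

\subsection{Operator-valued semicircular families}

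We use operator-valued free cumulants as in \cite{Speicher}. There are at most $4^\ell$ non-crossing partitions of $\ell$ points, and their M\"obius function is bounded by $4^\ell$ \cite[Lectures 9--10]{NS}.

\begin{fact}[\cite{Shl99}] \label{fact: semicircular}
Let $\eta_1,\dots,\eta_m$ be normal completely positive maps on $\cA$ with $\tau(\eta_i(a)a') = \tau(a\eta_i(a'))$. There is a tracial von Neumann algebra containing $\cA$ and a self-adjoint tuple $\bY$ whose only nonzero $\cA$-valued cumulants are $\kappa_2(Y_i a, Y_i) = \eta_i(a)$. Moreover, $\norm{Y_i} \leq 2\norm{\eta_i(1)}^{1/2}$.
\end{fact}

For $\bZ \in \cA_{\sa}^m$, we call $\bZ + \bY$ an \emph{$\cA$-semicircular family} with mean $\bZ$ and covariance $(\eta_i)$. Adding $t^{1/2}\bS$ replaces $\eta_i$ by $\eta_i + t\tau$.

\subsection{Conditional microstates free entropy}

Fix an embedding $\iota: \cB \to \mathbb{M}_{\cU}$, a sequence $\bB$ of self-adjoint generators of $\cB$, and bounded matrix representatives $\bB^{(n)}$ of $\iota(\bB)$. Let $R > \max_i \norm{X_i}$. For a neighborhood $\cO$ of the law of $(\bX,\bB)$, let $\Gamma_R^{(n)}(\cO)$ be the set of $\bX^{(n)} \in M_n(\C)_{\sa}^m$ with $\norm{X_i^{(n)}} \leq R$ such that the law of $(\bX^{(n)},\bB^{(n)})$ lies in $\cO$. Then
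\[
\chi^{\cU}(\bX \mid \cB,\iota) = \inf_{\cO} \lim_{n \to \cU} \left[ \frac{1}{n^2} \log \vol \Gamma_R^{(n)}(\cO) + m \log n \right],
\]
where volume and differential entropy $h$ refer to the inner product given by the normalized trace $\tr_n$.

\begin{fact} \label{fact: microstates} \emph{}
\begin{enumerate}[(1)]
\item This quantity does not depend on $R$, $\bB$, or $\bB^{(n)}$, and its supremum over $\cU$ and $\iota$ is $\overline{\chi}(\bX \mid \cB)$ \cite[Lemmas 4.2, 4.4, 4.9]{JP}. For $\cB = \C$ this supremum is $\chi(\bX)$.
\item Let $\bX^{(n)}$ be random matrix tuples such that, in probability as $n \to \cU$, the law of $(\bX^{(n)},\bB^{(n)})$ converges to that of $(\bX,\bB)$ and the operator norms are bounded. Suppose $\mathbb{P}(\norm{\bX^{(n)}}_2 \geq C + u) \leq e^{-Kn^2u^2}$ for some $C,K > 0$ and all $u > 0$. Then $\chi^{\cU}(\bX \mid \cB,\iota) \geq \lim_{n \to \cU} [n^{-2} h(\bX^{(n)}) + m \log n]$ \cite[Theorem 4.10]{JP}.
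\item If $y$ is a single variable with law $\mu$, then $\chi(y) = \iint \log|u-v|\,d\mu(u)\,d\mu(v) + \frac34 + \frac12 \log 2\pi$, and this value does not depend on $\cU$ \cite{VoiFE2}.
\end{enumerate}
\end{fact}

Being an infimum over neighborhoods, $\chi^{\cU}(\bX \mid \cB,\iota)$ is upper semicontinuous in the law of $(\bX,\bB)$ on norm-bounded sets.

\subsection{Conditional non-microstates free entropy}

The \emph{conjugate variable} of $\bV$ over $\cB$ is the tuple $\xi \in L^2(\Ws(\cB,\bV))^m$, if it exists, such that
\[
\tau(\xi_i f(\bV)) = \sum_{f = f' x_i f''} \tau(f'(\bV))\,\tau(f''(\bV))
\]
for each monomial $f \in \cB\ip{x_1,\dots,x_m}$, the sum running over the occurrences of $x_i$. We put $\Phi^*(\bV:\cB) = \norm{\xi}_2^2$, or $\infty$ if there is no such $\xi$, and
\[
\chi^*(\bX:\cB) = c_m + \frac12 \int_0^\infty \left( \frac{m}{1+t} - \Phi^*(\bX + t^{1/2}\bS : \cB) \right) dt.
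\]

\begin{fact}[{\cite{VoiFE5}; see also \cite[\S 5]{JP}}] \label{fact: Fisher} \emph{}
\begin{enumerate}[(1)]
\item The conjugate variable of $\bV = \bX + t^{1/2}\bS$ is $t^{-1/2} E_{\Ws(\cB,\bV)}(\bS)$. Its norm decreases in $t$, and $m^2/\norm{\bV}_2^2 \leq \Phi^*(\bV:\cB) \leq m/t$.
\item If $\xi$ is the conjugate variable over $\cB$, then $E_{\Ws(\cB_0,\bV)}(\xi)$ is the conjugate variable over $\cB_0 \subseteq \cB$. Adjoining to $\cB$ an algebra free from $\Ws(\cB,\bV)$ does not change $\xi$.
\item $\Phi^*$ is lower semicontinuous in the joint law of $\bV$ and a generating tuple of $\cB$.
\end{enumerate}
\end{fact}

Both entropies are unchanged by adding scalars to $\bX$, and both increase by $m \log \lambda$ when $\bX$ is replaced by $\lambda\bX$ with $\lambda > 0$.

Let $\cD$ be a finite-dimensional abelian algebra. A \emph{$\cD$-multiplier} is a real function $T(i,p,q) = T(i,q,p)$ of an index $i$ and two minimal projections of $\cD$. It acts on tuples by $(T\bV)_i = \sum_{p,q} T(i,p,q)\, pV_iq$. The blocks $pV_iq$ are orthogonal, so the norm of $T$ on $L^2$ is at most $\max |T|$. If $\xi$ is the conjugate variable of $\bV$ over an algebra containing $\cD$, then testing against $qfp$ gives
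\begin{equation} \label{eq: blocks}
\tau(p\xi_i q f(\bV)) = \sum_{f = f'x_if''} \tau(q f'(\bV))\,\tau(f''(\bV)p).
\end{equation}

\begin{lemma} \label{lem: multiplier}
If $T$ and $T'$ are $\cD$-multipliers and $T$ is nowhere zero, then
\[
\Phi^*(T\bV + T'\bS : \cD) \leq (\min |T|)^{-2}\, \Phi^*(\bV:\cD).
\]
\end{lemma}

\begin{proof}
Let $\xi$ be the conjugate variable of $\bV$ over $\cD$, and hence over $\Ws(\cD,\bS)$. Put $\bW = T\bV + T'\bS$ and view $f(\bW)$ as a polynomial in $\bV$. By \eqref{eq: blocks} and traciality,
\[
\tau(p\xi_iq f(\bW)) = T(i,p,q) \sum_{f = f'x_if''} \tau(qf'(\bW))\,\tau(f''(\bW)p).
\]
Dividing by $T(i,p,q)$ and summing over $p,q$ shows that $E_{\Ws(\cD,\bW)}(T^{-1}\xi)$ is the conjugate variable of $\bW$.
\end{proof}

\section{Semicircular families with singular covariance} \label{sec: construction}

\begin{notation} \label{not: setup}
Fix a separable embeddable $\cB$ and $m \geq 1$ with $(m,\cB) \neq (1,\C)$. If $m \geq 2$, let $e_1 = 1$ and $\cB_0 = \C$. If $m = 1$, choose nonzero projections $e_1 + e_2 = 1$ in $\cB$ and let $\cB_0 = \C e_1 \oplus \C e_2$. Put
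\[
\alpha_k = \tau(e_k), \qquad r = \sum_k \alpha_k^2, \qquad \varkappa = m - r > 0.
\]
For an $m$-tuple $\bV$, write
\[
V^\circ = \sum_k e_k V_1 e_k, \qquad \Pi \bV = (V^\circ,0,\dots,0), \qquad \Pi^\perp = 1 - \Pi.
\]
Thus $\Pi$ is a $\cB_0$-multiplier. For $m \geq 2$ it is simply the projection onto the first variable. The construction depends on a large integer $d_0$. Constants $C$ depend only on $m$ and the $\alpha_k$.
\end{notation}

\subsection{The variance profile}

Let $\Omega = (\mathbb{Z}/2)^{\N}$ with Haar measure $d\omega$. Its characters are $w_g(\omega) = \prod_{\ell \in g}(-1)^{\omega_\ell}$ for finite $g \subseteq \N = \{1,2,\dots\}$. Put $d_{j+1} = 17d_j + 1$, and write $[d] = \{1,\dots,d\}$. Label the $16d_j + 1$ coordinates in $[d_{j+1}] \setminus [d_j]$ as $\theta_0,\dots,\theta_{16d_j}$, and set
\[
\varphi_j(\omega) = (-1)^{\theta_0 + \theta_1\theta_2 + \theta_3\theta_4 + \dots + \theta_{16d_j-1}\theta_{16d_j}}.
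\]
Let $\nu$ be the product measure that is uniform on the first $d_0$ coordinates and has density $1 + \varphi_j/2$ on the $j$th block, for each $j \geq 0$. For $s \in [0,1]$, let $\nu_s = (1-s)\nu + s\,d\omega$. The marginal of $\nu_s$ on the first $d_j$ coordinates has density
\[
\rho_{s,j} = s + (1-s) \prod_{\ell=0}^{j-1} (1 + \varphi_\ell/2).
\]
In particular, $\rho_{s,0} = 1$ and $\rho_{s,j} \geq \max(s,2^{-j})$.

\begin{lemma} \label{lem: measure} \emph{}
\begin{enumerate}[(1)]
\item If $g \not\subseteq [d_j]$, then $|\widehat{\nu}_s(g)| \leq 2^{-8d_j}$.
\item There are sets $F_j$ depending on the first $d_j$ coordinates whose Haar measures $|F_j|$ tend to $0$ while $\nu(F_j) \to 1$.
\item $\int \log \rho_{s,j}\,d\omega \to \log s$ as $j \to \infty$, where $\log 0 = -\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Fourier coefficients of $(-1)^{\theta_1\theta_2}$ are $\pm 1/2$. Hence $\varphi_j$ has mean zero and Fourier coefficients of size at most $2^{-8d_j}$. The coefficient $\widehat{\nu}(g)$ is a product over blocks of numbers of modulus at most one, and $g$ meets a block with index at least $j$. This proves (1).

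The $\varphi_\ell$ are independent signs, with mean $0$ under Haar measure and mean $1/2$ under $\nu$. So (2) holds with $F_j = \{\sum_{\ell<j} \varphi_\ell > j/4\}$. Next, $\int \log \rho_{0,j} = \frac{j}{2}\log\frac34$, which is (3) for $s = 0$. By the law of large numbers, $\rho_{0,j} \to 0$ almost everywhere for Haar measure. For $s > 0$, the bounds $\log s \leq \log \rho_{s,j} \leq \rho_{s,j}^{1/2}$ give uniform integrability, and (3) follows.
\end{proof}

\subsection{The diagonal variable}

Let $Q: [0,1] \to [-2,2]$ be the quantile function of the standard semicircle law. Then $y_\infty(\omega) = Q(\sum_\ell 2^{-\ell}\omega_\ell)$ is standard semicircular. Let $y_0$ be its conditional expectation given the first $d_0$ coordinates, and put
\[
y = y_0 + \sum_{\ell > d_0} 16^{-\ell} w_{\{\ell\}}.
\]

\begin{lemma} \label{lem: diagonal}
For each $d \geq d_0$, the images under $y$ of the $2^d$ cylinders of length $d$ lie in disjoint closed intervals. In particular, $y$ generates $L^\infty(\Omega)$. The law $\mu$ of $y$ satisfies $\mu(I) \leq 3|I|^{1/4}$ for every interval $I$. As $d_0 \to \infty$, we have $\norm{y - y_\infty} \to 0$ and $\chi(y) \to c_1$.
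\end{lemma}

\begin{proof}
The semicircle density is at most $1/\pi$, so the values of $y_0$ are at least $\pi 2^{-d_0}$ apart. The intervals spanned by the images of the cylinders of length $d_0$ are therefore at least $2^{-d_0}$ apart. By the rapid decay of $16^{-\ell}$, those of length $d \geq d_0$ are at least $16^{-d}$ apart.

If $16^{-d_0} \leq |I| \leq 1$, then $I$ meets at most $2^{d_0}|I| + 2$ of the intervals of level $d_0$, so $\mu(I) \leq |I| + 2 \cdot 2^{-d_0} \leq 3|I|^{1/4}$. If $16^{-d-1} \leq |I| < 16^{-d}$ with $d \geq d_0$, then $\mu(I) \leq 2^{-d} \leq 2|I|^{1/4}$. Uniform continuity of $Q$ gives $\norm{y - y_\infty} \to 0$. The bound on $\mu(I)$ makes $\log|u-v|$ uniformly integrable, so $\chi(y) \to c_1$ by Fact \ref{fact: microstates} (3).
\end{proof}

\subsection{The tuples}

\begin{definition} \label{def: tuples}
Let $\cA = \cB_0 \otimes L^\infty(\Omega)$, and define $P_s : \cA \to \cA$ by $P_s(b \otimes f) = \tau(b)\, 1 \otimes (\nu_s * f)$. Let $\bY_s$ be a centered $\cA$-semicircular $m$-tuple with all covariances equal to $P_s$. Put
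\[
Z = \sum_k \alpha_k^{1/2} e_k \otimes y, \qquad \bZ = (Z,0,\dots,0), \qquad \bX_s = \bZ + \Pi^\perp \bY_s.
\]
We regard $\bX_s$ as a tuple in $\Ws(\cA,\bY_s) *_{\cB_0} \cB$.
\end{definition}

Fact \ref{fact: semicircular} applies because every measure on $\Omega$ is symmetric. Note that $\norm{\bX_s}_2^2 = r\norm{y}_2^2 + \varkappa$, which tends to $m$ as $d_0 \to \infty$.

Let $\cD_j \subseteq \cA$ consist of the elements depending on the first $d_j$ coordinates, and let $E_j = E_{\cD_j}$. The minimal projections of $\cD_j$ are $p = e_k \otimes 1_{[\omega]}$, where $[\omega]$ is a cylinder of length $d_j$. A real function $F$ of the first $d_j$ coordinates defines a $\cD_j$-multiplier $[F]$, with value $F(\omega + \omega')$ at $p = e_k \otimes 1_{[\omega]}$ and $q = e_{k'} \otimes 1_{[\omega']}$. For such $p$ and $q$ we have
\begin{equation} \label{eq: kernel}
pP_s(q) = \rho_{s,j}(\omega + \omega')\,\tau(q)\,p,
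\end{equation}
and consequently
\begin{equation} \label{eq: block norm}
\norm{[F]\Pi^\perp \bY_s}_2^2 = \varkappa \int F^2\,d\nu_s.
\end{equation}

We will estimate moments in the Wiener algebra
\[
\bbA = \Big\{ a = \sum_g b_g \otimes w_g : \ b_g \in \cB_0, \ \norm{a}_{\bbA} := \sum_g \norm{b_g} < \infty \Big\}.
\]
This is a Banach algebra containing $Z$, and its norm dominates the operator norm. The maps $E_j$ and $P_s$ are contractions on $\bbA$, and the minimal projections of $\cD_j$ have $\bbA$-norm one.

\section{Conditional Microstates Free Entropy} \label{sec: microstates}

\begin{proposition} \label{prop: chi}
For each $s \in [0,1]$, the algebra $\Ws(\cB,\bX_s)$ is embeddable, and for all $\cU$ and $\iota$,
\[
\overline{\chi}(\bX_s \mid \cB) = \chi^{\cU}(\bX_s \mid \cB,\iota) = r\,\chi(y) + \frac{\varkappa}{2}\log(2\pi e s).
\]
\end{proposition}

\begin{proof}
Fix $\cU$ and $\iota$. Include the $e_k$ among the generators of $\cB$, and represent them by projections $e_k^{(n)}$ with sum $1$ and ranks $n_k$, where $n_k/n \to \alpha_k$. These define $\Pi$ on matrix tuples. We write the nonzero entry of $\Pi\bX^{(n)}$ as $\bigoplus_k \alpha_k^{1/2} y_k^{(n)}$ with $y_k^{(n)} \in M_{n_k}(\C)_{\sa}$.

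On a subspace of dimension $D$, normalize log-volume by $n^{-2}(\log\vol + D\log n)$, and normalize entropy in the same way. These quantities add over orthogonal sums. The map $y_k^{(n)} \mapsto \alpha_k^{1/2}y_k^{(n)} \in M_n(\C)$ multiplies lengths by $(\alpha_k n_k/n)^{1/2} \sim n_k/n$. Hence, as the microstate spaces of $y$ shrink, their contribution in the $k$th corner tends to $\alpha_k^2\chi(y)$. The space $\ran \Pi^\perp$ has dimension $(\varkappa + o(1))n^2$. Its ball of radius $\varkappa^{1/2}$ has normalized log-volume $\varkappa c_1 + o(1)$, and this is also the normalized entropy of $\Pi^\perp\bS^{(n)}$ for a GUE tuple $\bS^{(n)}$.

Fix $j$. By Lemma \ref{lem: diagonal}, we can partition $\R$ into intervals $J_\omega$, each containing in its interior the image of one cylinder $[\omega]$ of length $d_j$. The projections $1_{J_\omega}(y_k^{(n)})$ model the minimal projections of $\cD_j$. Let $T^{(n)}$ be the corresponding multiplier $[\rho_{s,j}^{1/2}]$, restricted to $\ran\Pi^\perp$. It depends measurably on the $y_k^{(n)}$. As their laws approach that of $y$, counting the dimensions of the blocks gives
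\begin{equation} \label{eq: det}
\frac{1}{n^2}\log\det T^{(n)} \to \frac{\varkappa}{2}\int \log\rho_{s,j}\,d\omega.
\end{equation}
Put $H_j = r\chi(y) + \varkappa c_1 + \frac{\varkappa}{2}\int\log\rho_{s,j}\,d\omega$. By Lemma \ref{lem: measure} (3), $H_j$ tends to the value in the statement.

($\leq$) Each function $1_{J_\omega}$ is continuous near the spectrum of $y$, so on sufficiently accurate microstates it is uniformly approximated in $2$-norm by a polynomial. Also, \eqref{eq: block norm} gives $\norm{[\rho_{s,j}^{-1/2}]\Pi^\perp\bY_s}_2^2 = \varkappa$. Given $\epsilon > 0$, we can therefore choose $\cO$ so that, for $\cU$-many $n$, every $\bX^{(n)} \in \Gamma_R^{(n)}(\cO)$ has the following properties: the $y_k^{(n)}$ lie in prescribed microstate spaces of $y$, the two sides of \eqref{eq: det} differ by at most $\epsilon$, and
\[
\norm{(T^{(n)})^{-1}\Pi^\perp\bX^{(n)}}_2^2 \leq \varkappa + \epsilon.
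\]
For fixed $\Pi\bX^{(n)}$, the last condition confines $\Pi^\perp\bX^{(n)}$ to an ellipsoid. Fubini's theorem gives $\chi^{\cU}(\bX_s \mid \cB,\iota) \leq H_j$. Now let $j \to \infty$.

($\geq$) Let $\bX_{s,j} = \bZ + [\rho_{s,j}^{1/2}]\Pi^\perp\bS$. By \eqref{eq: kernel}, this is the tuple of Definition \ref{def: tuples} with $P_s$ replaced by $P_sE_j$. The maps $P_sE_j$ are contractions converging pointwise to $P_s$ on $\bbA$. So the $\cB_0$-valued moments of $\bX_{s,j}$ converge to those of $\bX_s$. By freeness over $\cB_0$, the joint laws with $\cB$ converge too, and the norms are uniformly bounded.

Choose the $y_k^{(n)}$ independently and uniformly from unitarily invariant microstate spaces of $y$, shrinking slowly enough that their normalized log-volumes tend to $\chi(y)$. Let $\bZ^{(n)}$ be the corresponding element of $\ran\Pi$. With an independent GUE tuple $\bS^{(n)}$, put
\[
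\bX^{(n)} = \bZ^{(n)} + T^{(n)}\Pi^\perp\bS^{(n)}.
\]
By the chain rule for classical entropy and \eqref{eq: det}, its normalized entropy tends to $H_j$.

To identify the limiting law, take one more GUE matrix $G^{(n)}$. By unitary invariance, we may couple $y_k^{(n)}$ with $e_k^{(n)}G^{(n)}e_k^{(n)}$ so that they have the same ordered eigenvectors. Then $\norm{y_k^{(n)} - \psi_k(e_k^{(n)}G^{(n)}e_k^{(n)})}_2 \to 0$ in probability, where $\psi_k$ is the bounded increasing map carrying the limiting semicircle law of that corner to $\mu$. By asymptotic freeness \cite{Voi98}, the limit $G$ of $G^{(n)}$ is free from $\cB$, so $\Ws(\cB_0,G)$ is free from $\cB$ over $\cB_0$. Thus $(\bZ^{(n)},\bB^{(n)})$ converges in law to $(\bZ,\bB)$. As $\bS^{(n)}$ is asymptotically free from these matrices, $(\bX^{(n)},\bB^{(n)})$ converges in law to $(\bX_{s,j},\bB)$ in probability.

The norm and tail conditions of Fact \ref{fact: microstates} (2) follow from those for $\bS^{(n)}$. Hence $\chi^{\cU}(\bX_{s,j} \mid \cB,\iota) \geq H_j$. Letting $j \to \infty$, upper semicontinuity gives the lower bound, and a diagonal argument gives embeddability.
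\end{proof}

Suppose $y$ is diffuse and $y^{(n)}$ are fixed microstates for it. The \emph{$1$-bounded entropy} of $\Ws(y,\bY)$ is
\[
h(\Ws(y,\bY)) = \sup_{\epsilon > 0}\inf_{\cO}\limsup_{n \to \infty} \frac{1}{n^2}\log K_\epsilon(\Gamma_R^{(n)}(\cO)),
\]
where $\Gamma_R^{(n)}(\cO)$ is the microstate space of $\bY$ relative to $y^{(n)}$ and $K_\epsilon$ is the covering number in $2$-norm. It is an invariant of the algebra, which is called \emph{strongly $1$-bounded} if $h < \infty$ \cite{Jung07,Hayes}. The next statement is an instance of Hayes's results on singular bimodules \cite{Hayes}, but the direct proof is short.

\begin{proposition} \label{prop: 1-bounded}
If $m \geq 2$, then $h(\Ws(\bX_0)) = 0$.
\end{proposition}

\begin{proof}
Here $\bX_0 = (y,\bY)$, where $\bY$ has $m-1$ entries. By \eqref{eq: block norm} and Lemma \ref{lem: measure} (2),
\begin{equation} \label{eq: singular}
\norm{\bY - [1_{F_j}]\bY}_2^2 = (m-1)(1 - \nu(F_j)) \to 0.
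\end{equation}
Fix $\epsilon > 0$ and take $j$ large. Then all sufficiently accurate microstates of $\bY$ relative to $y^{(n)}$ lie within $\epsilon/2$ of the range of the matrix multiplier $[1_{F_j}]$ built from $y^{(n)}$. This range is a fixed subspace of dimension $((m-1)|F_j| + o(1))n^2$. The normalized logarithm of the covering number is therefore at most $(m-1)|F_j|\log(1 + CR/\epsilon) + o(1)$. Letting $j \to \infty$ gives $h \leq 0$, and embeddability gives $h \geq 0$.
\end{proof}

\section{Conditional Non-Microstates Free Entropy} \label{sec: non-microstates}

Throughout this section, $s \in [0,1]$, $t > 0$, and $\bV = \bX_s + t^{1/2}\bS$. The algebra $\Ws(\cA,\bY_s,\bS)$ is free from $\cB$ over $\cB_0$, so $E_{\Ws(\cB,\bV)}(\bS) = E_{\Ws(\cB_0,\bV)}(\bS)$. Thus $\bV$ has the same conjugate variable $\xi$ over $\cB$ and over $\cB_0$, and we write
\[
\phi_s(t) = \Phi^*(\bV:\cB) = \Phi^*(\bV:\cB_0) = \norm{\Pi^\perp\xi}_2^2 + \norm{\xi^\circ}_2^2.
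\]
We estimate the two terms in turn.

\subsection{The band part}

The following is a version with coefficients of the Wick testing lemma of \cite[\S 3]{OpenAI}.

\begin{lemma} \label{lem: Wick}
Let $\bW \in \cN_{\sa}^m + t^{1/2}\bS$, where $\bS$ is free from $\cN$. Fix indices $\bi = (i_1,\dots,i_\ell)$ and projections $p_0,\dots,p_\ell \in \cN$, where $\ell \geq 0$. Define a linear functional on $\cN\ip{x_1,\dots,x_m}$ by the following formula on monomials:
\[
L_{\bi,p}(f) = \sum_{f = f_0x_{i_1}f_1\cdots x_{i_\ell}f_\ell} \tau(p_0f_0(\bW)) \cdots \tau(p_\ell f_\ell(\bW)).
\]
Then $|L_{\bi,p}(f)| \leq t^{-\ell/2}\norm{f(\bW)}_2$.
\end{lemma}

\begin{proof}
Identify $L^2(\Ws(\cN,\bS))$ with the Fock space $\bigoplus_{\ell \geq 0}\bigoplus_{\bi \in [m]^\ell} L^2(\cN)^{\otimes(\ell+1)}$, on which $S_i$ is the sum of a creation operator and its adjoint \cite{Shl99}. Expand $f(\bW)$ applied to the vacuum, and group the terms according to the positions of the creation operators that are never cancelled. The component indexed by $\bi$ is
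\[
t^{\ell/2}\sum_{f = f_0x_{i_1}f_1\cdots x_{i_\ell}f_\ell} E_{\cN}(f_0(\bW)) \otimes \dots \otimes E_{\cN}(f_\ell(\bW)).
\]
Pair it with $p_0 \otimes \dots \otimes p_\ell$, which has norm at most one.
\end{proof}

The tuple $\bV$ is $\cA$-semicircular with mean $\bZ$ and covariance
\[
\eta_1(a) = \sum_k e_kP_s((1-e_k)a) + t\tau(a), \qquad \eta_i(a) = P_s(a) + t\tau(a) \quad (i \geq 2).
\]
These maps commute with $E_j$. By \eqref{eq: kernel}, for $a \in \cD_j$ we have
\begin{equation} \label{eq: sigma}
\eta_i(a) = \sum_{p,q}\sigma(i,p,q)\,\tau(qa)\,p, \qquad \text{where } \sigma = t + [\rho_{s,j}]\Pi^\perp
\end{equation}
is a $\cD_j$-multiplier. The next lemma says that $\bV$ is very nearly semicircular over $\cD_j$, even though $\nu_s$ is far from $\rho_{s,j}\,d\omega$.

\begin{lemma} \label{lem: cumulants}
Fix $j$, and put $\delta = 16^{-d_j}$ and $\bW = \bV - E_j\bZ$. The $\cD_j$-valued cumulants of $\bW$ have the form
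\[
\kappa_\ell(W_{i_1}a_1,\dots,W_{i_{\ell-1}}a_{\ell-1},W_{i_\ell}) = 1_{\{\ell = 2,\ i_1 = i_2\}}\,\eta_{i_1}(a_1) + \kappa'_{\bi}(a_1,\dots,a_{\ell-1}),
\]
where $\norm{\kappa'_{\bi}(a_1,\dots,a_{\ell-1})}_{\bbA} \leq (48\delta)^\ell \norm{a_1}_{\bbA}\cdots\norm{a_{\ell-1}}_{\bbA}$.
\end{lemma}

\begin{proof}
The $\cA$-valued moments of $\bW$ are sums over non-crossing partitions into singletons and pairs with matching indices. A singleton inserts an entry of $\bZ - E_j\bZ$, which has $\bbA$-norm at most $\sum_{\ell > d_j}16^{-\ell} \leq \delta$. A pair applies $\eta_i$ to what it encloses. Split
\[
\eta_i = \eta_iE_j + \eta_i(1 - E_j),
\]
and call a pair \emph{coarse} or \emph{fine} according to the summand that it carries. By Lemma \ref{lem: measure} (1), the second summand has norm at most $2^{-8d_j} = \delta^2$ on $\bbA$.

Let $M'_{\bi}(a_1,\dots,a_{\ell-1}) \in \cD_j$ be $E_j$ applied to the sum over those partitions that have only singletons and fine pairs. There are at most $3^\ell$ of them, so this multilinear map has norm at most $(3\delta)^\ell$ with respect to $\norm{\cdot}_{\bbA}$. Define $\kappa'$ from $M'$ by the $\cD_j$-valued moment-cumulant relation, which is algebraic and needs no positivity. M\"obius inversion bounds the norm of $\kappa'_{\bi}$ by $16^\ell(3\delta)^\ell$.

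Now compute a $\cD_j$-valued moment of $\bW$ by first fixing the set of coarse pairs. Group the other positions into regions according to the innermost coarse pair enclosing them, with one outer region. The map $\eta_iE_j$ factors through $E_j$ and takes values in $\cD_j$. Hence summing over the singletons and fine pairs evaluates $M'$ on each region, in nested fashion. Expand each $M'$ in terms of $\kappa'$. The result is the sum over all non-crossing partitions in which each block carries $\kappa'$, except that a pair with matching indices $i$ may carry $\eta_i$ instead. The claim follows because moments determine cumulants.
\end{proof}

\begin{proposition} \label{prop: band}
For all sufficiently large $d_0$ and all $s \in [0,1]$,
\begin{align}
\norm{\Pi^\perp\xi}_2 &\leq C\log(e/t) && \text{for } 0 < t \leq 1, \label{eq: band small} \\
\norm{\Pi^\perp\xi - (1+t)^{-1}\Pi^\perp\bV}_2 &\leq C4^{-d_0} && \text{for } t \geq 4^{-d_0}. \label{eq: band large}
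\end{align}
\end{proposition}

\begin{proof}
Let $j \geq 0$ be the least index with $t \geq 4^{-d_j}$, and take $\delta$ and $\bW$ as in Lemma \ref{lem: cumulants}. Let $\zeta$ be the conjugate variable of $\bV$, or equivalently of $\bW$, over $\cD_j$. Summing over the minimal projections of $\cD_j$, put
\[
\Lambda = \sum_p \tau(p)^{-1} = 4^{d_j}\sum_k\alpha_k^{-1}.
\]
Then $\delta\Lambda = C4^{-d_j}$. Since $t^{1/2} \geq 2^{-d_j}$, we have $48m\delta\Lambda \leq t^{1/2}/2$ as soon as $d_0$ is large, whatever the value of $j$.

For a monomial $f$ with coefficients in $\cD_j$, expand $\tau(W_if(\bW))$ according to the block containing the first position. Writing $\bar f = E_j(f(\bW))$, we get
\[
\tau(W_if(\bW)) = \sum_{\ell \geq 0}\ \sum_{\bi \in [m]^\ell}\ \sum_{f = f_0x_{i_1}f_1\cdots x_{i_\ell}f_\ell} \tau\big(\kappa_{\ell+1}(W_i\bar f_0,W_{i_1}\bar f_1,\dots,W_{i_\ell})\,\bar f_\ell\big).
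\]
Insert the formula of Lemma \ref{lem: cumulants}. By \eqref{eq: sigma} and \eqref{eq: blocks}, the $\eta_i$ term contributes $\tau((\sigma\zeta)_if(\bW))$. In the other terms, substitute $E_j(a) = \sum_p p\,\tau(pa)/\tau(p)$. This yields
\[
\tau\big((W_i - (\sigma\zeta)_i)f(\bW)\big) = \sum_{\ell \geq 0}\ \sum_{\bi \in [m]^\ell}\ \sum_{p_0,\dots,p_\ell} \frac{\tau(\kappa'_{(i,\bi)}(p_0,\dots,p_{\ell-1})p_\ell)}{\tau(p_0)\cdots\tau(p_\ell)}\,L_{\bi,p}(f).
\]
The identity extends linearly to all polynomials $f$. By Lemmas \ref{lem: Wick} and \ref{lem: cumulants}, its right side has modulus at most
\[
\sum_{\ell \geq 0} m^\ell(48\delta\Lambda)^{\ell+1}t^{-\ell/2}\norm{f(\bW)}_2 \leq 96\delta\Lambda\norm{f(\bW)}_2.
\]
Both $\bW$ and $\sigma\zeta$ have entries in $L^2(\Ws(\cD_j,\bW))$. We conclude that $\norm{\bW - \sigma\zeta}_2 \leq C4^{-d_j}$.

Now $\Pi^\perp\bW = \Pi^\perp\bV$ has squared norm $\varkappa(1+t)$, and $\sigma \geq 2^{-j}$ on $\ran\Pi^\perp$. Moreover, $\Pi^\perp\xi = E_{\Ws(\cB_0,\bV)}(\Pi^\perp\zeta)$ by Fact \ref{fact: Fisher} (2). Thus $\norm{\Pi^\perp\xi}_2 \leq C2^j$ for $t \leq 1$. If $j \geq 1$, minimality of $j$ gives $2^j \leq 2d_{j-1} \leq \log_2(1/t)$, which proves \eqref{eq: band small}. If $t \geq 4^{-d_0}$, then $j = 0$ and $\sigma = 1+t$ on $\ran\Pi^\perp$, which proves \eqref{eq: band large}.
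\end{proof}

\subsection{The diagonal part}

Conditioning on $\cD_j$ removes almost all of $Z$, so the preceding argument gives no useful bound for $\xi^\circ$. We use invariance under unitary conjugation instead. For $\cB_0 = \C$, identity \eqref{eq: commutator} below is due to Voiculescu \cite{VoiFE6}.

\begin{lemma} \label{lem: commutator}
We have
\begin{equation} \label{eq: commutator}
\sum_{i,k}e_k[\xi_i,V_i]e_k = 0.
\end{equation}
Consequently, for every $\lambda \in \R$,
\begin{equation} \label{eq: commutator bound}
\norm{[V^\circ,\xi^\circ]}_2 \leq C(1+t^{1/2})\norm{\Pi^\perp\xi - \lambda\Pi^\perp\bV}_2.
\end{equation}
\end{lemma}

\begin{proof}
Put $K(a,a') = \sum_k\tau(ae_k)\tau(e_ka')$, so that $K(ab,a') = K(a,ba')$ for $b \in \cB_0$. Let $f$ be a monomial with coefficients in $\cB_0$, and suppress evaluation at $\bV$. The definition of $\xi$ and traciality give
\[
\sum_{i,k}\tau(\xi_i[V_i,e_kfe_k]) = \sum_i\sum_{f = f'x_if''}\big(K(f'V_i,f'') - K(f',V_if'')\big).
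\]
The right side telescopes to $K(f,1) - K(1,f) = 0$, proving \eqref{eq: commutator}. In other words,
\[
[V^\circ,\xi^\circ] = \sum_{i,k}e_k[(\Pi^\perp\xi)_i,(\Pi^\perp\bV)_i]e_k.
\]
Subtracting $\lambda\Pi^\perp\bV$ from $\Pi^\perp\xi$ does not change the commutators, and $\norm{(\Pi^\perp\bV)_i} \leq 4(1+t^{1/2})$.
\end{proof}

\begin{proposition} \label{prop: Fisher}
For all sufficiently large $d_0$, we have $\phi_s(t) \leq Ct^{-31/32}$ for $s \in [0,1]$ and $t \in (0,1]$. For each fixed $t > 0$, we have $\phi_s(t) \to m/(1+t)$ as $d_0 \to \infty$, uniformly in $s$.
\end{proposition}

\begin{proof}
We have $V^\circ = Z + t^{1/2}S^\circ$. By Fact \ref{fact: Fisher} (1), $\norm{\xi^\circ}_2 \leq t^{-1/2}$ and
\begin{equation} \label{eq: projection}
t^{1/2}\norm{\xi^\circ}_2^2 = \ip{\xi^\circ,S^\circ}.
\end{equation}
Let $\Delta = [Z,\cdot\,]$, a bounded self-adjoint operator on $L^2$. Since $\bS$ is free from $\cA$, Lemma \ref{lem: diagonal} and a dyadic decomposition in $|u-v|$ give
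\[
\beta := \ip{S^\circ,(t+\Delta^2)^{-1}S^\circ} = \sum_k\alpha_k^2\iint\frac{d\mu(u)\,d\mu(v)}{t + \alpha_k(u-v)^2} \leq Ct^{-7/8}.
\]
As $\norm{S^\circ} \leq 2$, we have $\norm{\Delta\xi^\circ}_2 \leq \norm{[V^\circ,\xi^\circ]}_2 + 4t^{1/2}\norm{\xi^\circ}_2$. So \eqref{eq: projection} and the Cauchy-Schwarz inequality yield
\[
t^{1/2}\norm{\xi^\circ}_2^2 \leq \beta^{1/2}\big(t\norm{\xi^\circ}_2^2 + \norm{\Delta\xi^\circ}_2^2\big)^{1/2} \leq \beta^{1/2}\big(5t^{1/2}\norm{\xi^\circ}_2 + \norm{[V^\circ,\xi^\circ]}_2\big).
\]
Hence, for $t \leq 1$, using \eqref{eq: commutator bound} with $\lambda = 0$ and \eqref{eq: band small},
\[
\norm{\xi^\circ}_2^2 \leq 25\beta + 2(\beta/t)^{1/2}\norm{[V^\circ,\xi^\circ]}_2 \leq Ct^{-15/16}\log(e/t).
\]
Together with \eqref{eq: band small}, this proves the first assertion.

Now fix $t$ and let $d_0 \to \infty$. All of the following limits are uniform in $s$. By \eqref{eq: band large} and \eqref{eq: commutator bound}, we have $\norm{\Pi^\perp\xi}_2^2 \to \varkappa/(1+t)$ and $\norm{[V^\circ,\xi^\circ]}_2 \to 0$. Put
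\[
Z_\infty = \sum_k\alpha_k^{1/2}e_k \otimes y_\infty, \qquad U = Z_\infty + t^{1/2}S^\circ, \qquad U' = t^{1/2}Z_\infty - S^\circ.
\]
The joint law of $U$ and $U'$ does not depend on $d_0$ or $s$. Since $\norm{U - V^\circ} \to 0$, we have $\norm{[U,\xi^\circ]}_2 \to 0$. Since $\ip{\xi^\circ,V^\circ} = \sum_k\alpha_k^2$ by \eqref{eq: blocks}, we also have $\ip{\xi^\circ,U} \to r$.

In the corner cut out by $e_k$, the elements $Z_\infty$ and $S^\circ$ are free centered semicirculars with the same variance $\alpha_k$. So $U$ and $U'$ are free centered semicirculars in each corner. As $U$ is diffuse there, the spectral measure of the vector $U'$ for the operator $[U,\cdot\,]$ has no atom at zero. Thus for each $\epsilon > 0$ there is an $L^2$ vector $K$, whose norm does not depend on $d_0$ or $s$, with $\norm{U' - [U,K]}_2 < \epsilon$. Then
\[
|\ip{\xi^\circ,U'}| \leq \epsilon t^{-1/2} + \norm{K}_2\norm{[U,\xi^\circ]}_2,
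\]
so $\ip{\xi^\circ,U'} \to 0$. Finally, $(1+t)S^\circ = t^{1/2}U - U'$, and \eqref{eq: projection} gives $\norm{\xi^\circ}_2^2 \to r/(1+t)$. Since $r + \varkappa = m$, the proof is complete.
\end{proof}

\subsection{Integration along the heat flow}

\begin{proposition} \label{prop: chi star}
As $d_0 \to \infty$, we have $\chi^*(\bX_s:\cB) \to c_m$ uniformly in $s \in [0,1]$. For each sufficiently large $d_0$, the function $s \mapsto \chi^*(\bX_s:\cB)$ is continuous on $(0,1)$.
\end{proposition}

\begin{proof}
The integrand $m/(1+t) - \phi_s(t)$ is bounded in modulus by $Ct^{-31/32}$ on $(0,1]$, by Proposition \ref{prop: Fisher}. It is bounded by $Ct^{-2}$ on $[1,\infty)$, by Fact \ref{fact: Fisher} (1). The first claim follows from Proposition \ref{prop: Fisher} and dominated convergence.

For the second, let $s_1,s_2 \in (0,1)$ and $0 < t_1 < t_2$, and put $\lambda^2 = (1-s_2)/(1-s_1)$ with $\lambda > 0$. Suppose that $\gamma = s_2 + t_2 - \lambda^2(s_1+t_1)$ is nonnegative, which holds when $s_1$ and $s_2$ are close enough. Comparing means and covariances, $\bX_{s_2} + t_2^{1/2}\bS$ has the same $\cA$-valued law as
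\[
(\Pi + \lambda\Pi^\perp)(\bX_{s_1} + t_1^{1/2}\bS) + \big((t_2-t_1)^{1/2}\Pi + \gamma^{1/2}\Pi^\perp\big)\bS',
\]
where $\bS'$ is another free semicircular tuple. Lemma \ref{lem: multiplier} with $\cD = \cB_0$ gives
\[
\phi_{s_2}(t_2) \leq \max(1,\lambda^{-2})\,\phi_{s_1}(t_1).
\]
Applying this with $(s_1,s_2) = (s,s')$ and with $(s_1,s_2) = (s',s)$, we obtain
\[
\phi_s(t+) \leq \liminf_{s' \to s}\phi_{s'}(t) \leq \limsup_{s' \to s}\phi_{s'}(t) \leq \phi_s(t-).
\]
Since $\phi_s$ is monotone, $\phi_{s'}(t) \to \phi_s(t)$ for all but countably many $t$. Dominated convergence applies again.
\end{proof}

\section{Proof of the Main Results} \label{sec: main}

\begin{theorem} \label{thm: range}
Let $\cB$ be a separable embeddable tracial von Neumann algebra, let $m \geq 1$, and suppose $(m,\cB) \neq (1,\C)$. Consider all self-adjoint $m$-tuples $\bX$ with $\norm{\bX}_2^2 = m$ in embeddable tracial von Neumann algebras containing $\cB$. The set of values of
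\[
\big(\overline{\chi}(\bX \mid \cB),\ \chi^*(\bX:\cB)\big)
\]
is exactly $\{(a,b) : -\infty \leq a \leq b < c_m\} \cup \{(c_m,c_m)\}$. Each value is attained by a tuple for which $\chi^{\cU}(\bX \mid \cB,\iota)$ does not depend on $\cU$ or $\iota$.
\end{theorem}

\begin{proof}
First, $\chi^*(\bS:\cB) = c_m$. The GUE model in Fact \ref{fact: microstates} (2), together with \eqref{eq: JP}, gives $\chi^{\cU}(\bS \mid \cB,\iota) = c_m$ for all $\cU$ and $\iota$.

($\subseteq$) Let $(a,b)$ be the pair attached to $\bX$. Then $a \leq b$ by \eqref{eq: JP}. For $\bV = \bX + t^{1/2}\bS$, we have $\Phi^*(\bV:\cB) \geq m/(1+t)$, so $b \leq c_m$. This bound on $\Phi^*$ is the Cauchy-Schwarz inequality applied to $\ip{\xi,\bV} = m$. If $b = c_m$, then equality holds for almost every $t$, and so $\xi = \bV/(1+t)$. The defining relation for $\xi$ is then the moment recursion of a semicircular family of variance $1+t$ free from $\cB$. Letting $t \to 0$, we see that $\bX$ is a standard semicircular family free from $\cB$. Hence $a = c_m$.

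($\supseteq$) It suffices to find tuples with $\norm{\bX}_2^2 \leq m$, since adding a suitable scalar to $X_1$ then gives equality without changing the entropies. The tuples $\lambda\bS$ with $\lambda \in [0,1]$ realize all pairs with $a = b$. So let $-\infty \leq a < b < c_m$, and consider the gap
\[
G(s) = \chi^*(\bX_s:\cB) - \overline{\chi}(\bX_s \mid \cB) = \chi^*(\bX_s:\cB) - r\chi(y) - \varkappa c_1 - \frac{\varkappa}{2}\log s,
\]
where we used Proposition \ref{prop: chi}. By Proposition \ref{prop: chi star}, for large $d_0$ the function $G$ is continuous on $(0,1)$, tends to $\infty$ as $s \to 0$, and has $G(0) = \infty$. By the same proposition and Lemma \ref{lem: diagonal}, we have $\limsup_{s \to 1}G(s) < b - a$ when $d_0$ is large enough. Therefore $G(s) = b - a$ for some $s \in [0,1)$.

Define $\lambda > 0$ by $m\log\lambda = b - \chi^*(\bX_s:\cB)$. Then $\lambda\bX_s$ has entropies $(a,b)$. As $d_0 \to \infty$, we have $\lambda \to e^{(b-c_m)/m} < 1$ and $\norm{\bX_s}_2^2 \to m$. Hence $\norm{\lambda\bX_s}_2^2 \leq m$ for large $d_0$. Embeddability and independence of $\cU$ and $\iota$ are part of Proposition \ref{prop: chi}.
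\end{proof}

The hypotheses cannot be weakened. For $(m,\cB) = (1,\C)$ the two entropies agree, and for non-embeddable $\cB$ there are no microstates.

We next compare Voiculescu's microstates free entropy dimension $\delta_0$ \cite{VoiFE3} with its non-microstates analog \cite{CS},
\[
\delta^*(\bX) = m - \liminf_{t \to 0}\frac{\chi^*(\bX + t^{1/2}\bS)}{\log t^{1/2}}.
\]
An embeddable tuple generating a diffuse algebra has $\delta_0 \geq 1$ \cite{Jung03}, and $\delta^* \leq m$ always. So the following separation is the largest possible for such tuples.

\begin{theorem} \label{thm: dimension}
For every $m \geq 2$ and $\epsilon > 0$, there is a self-adjoint $m$-tuple $\bX$ with $\norm{\bX}_2^2 = m$ such that $\Ws(\bX)$ is diffuse and embeddable, and
\[
\chi^*(\bX) > c_m - \epsilon, \qquad h(\Ws(\bX)) = 0.
\]
In particular, $\chi(\bX) = -\infty$, $\delta_0(\bX) = 1$, and $\delta^*(\bX) = m$.
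\end{theorem}

\begin{proof}
Take $\cB = \C$ and $\bX = m^{1/2}\bX_0/\norm{\bX_0}_2$. The scaling factor tends to $1$ as $d_0 \to \infty$. For large $d_0$, the assertions about embeddability, $\chi$, $h$, and $\chi^*$ follow from Propositions \ref{prop: chi}, \ref{prop: 1-bounded}, and \ref{prop: chi star}. Every finite generating tuple of a strongly $1$-bounded algebra has $\delta_0 \leq 1$ \cite{Jung07}, so $\delta_0(\bX) = 1$. Finally, $\chi^*(\bX + t^{1/2}\bS)$ lies between $\chi^*(\bX)$ and $c_m + \frac{m}{2}\log(1+t)$, so $\delta^*(\bX) = m$.
\end{proof}

\begin{corollary} \label{cor: chain}
There is an embeddable pair $(X_1,X_2)$ with $\chi^*(X_1,X_2) > -\infty$ such that
\[
\chi^*(X_2:\Ws(X_1)) = -\infty \qquad \text{and} \qquad \lim_{\lambda \downarrow 0}\big(\chi^*(X_1,\lambda X_2) - \log\lambda\big) = -\infty.
\]
\end{corollary}

\begin{proof}
Take $(X_1,X_2) = \bX_0$ with $m = 2$, $\cB = \C$, and $d_0$ large, so that $\Ws(X_1) = \cA$. By \eqref{eq: singular} and $\norm{[1_{F_j}]S_2}_2^2 = |F_j|$, we have $[1_{F_j}](X_2 + u^{1/2}S_2) \to X_2$ in $L^2$ for each $u > 0$. Thus $S_2 \in \Ws(\cA,X_2 + u^{1/2}S_2)$, as in \cite[Theorem 2.1]{MS}, and $\Phi^*(X_2 + u^{1/2}S_2:\cA) = 1/u$. This proves the first formula.

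Put $\psi_\lambda(u) = \Phi^*(X_2 + u^{1/2}S_2 : \Ws(X_1 + \lambda u^{1/2}S_1))$. Consider the conjugate variable of $(X_1,\lambda X_2) + t^{1/2}\bS$. Its first entry has squared norm at least $\Phi^*(X_1 + t^{1/2}S_1)$, and its second has squared norm $\lambda^{-2}\psi_\lambda(t/\lambda^2)$. Integrating and substituting $t = \lambda^2u$ gives
\[
\chi^*(X_1,\lambda X_2) - \log\lambda \leq \chi^*(X_1) + c_1 - \frac12\int_0^\infty\Big(\psi_\lambda(u) - \frac{1}{1+u}\Big)\,du.
\]
The integrand is nonnegative, and $\liminf_{\lambda \to 0}\psi_\lambda(u) \geq 1/u$ by Fact \ref{fact: Fisher} (3). By Fatou's lemma, the integral tends to $\infty$.
\end{proof}

\begin{remark}
The tuples in Theorem \ref{thm: dimension} have infinite free Fisher information, although $\Phi^*(\bX + t^{1/2}\bS)$ is integrable at $t = 0$. We do not know whether an embeddable tuple with $\Phi^*(\bX) < \infty$ can have $\chi(\bX) = -\infty$.
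\end{remark}

\end{document}
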